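\documentclass[leqno,11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\lec}{\lesssim}
\newcommand{\one}{\mathbf 1}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[Third derivatives up to a no-slip boundary]{Third derivative estimates for weak solutions of the Navier--Stokes equations up to a curved no-slip boundary}
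\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite energy weak solution of the Navier--Stokes equations in a smooth bounded domain of $\R^d$, $d\ge2$, with no-slip boundary condition has third spatial derivatives in $L^1$ up to the boundary, and that its pressure has second derivatives in $L^1$. Both norms are bounded linearly by the dissipation and a norm of the initial velocity. The corresponding estimate for the Stokes equations is false. The gain comes from time regularity of the wall pressure gradient, which the nonlinear term supplies at the scales where the local Reynolds number is below one. As applications, we bound the velocity gradient in $L^\infty_tL^1_x$, the wall pressure gradient in $L^1$, the wall shear stress in $L^{3/2}$ uniformly in the viscosity, and the velocity gradient of plane flows in $L^1_tL^\infty_x$.
\end{abstract}
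\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to estimate third derivatives of Navier--Stokes flows up to a no-slip wall, with no assumption that the flow is regular anywhere.

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded domain with $C^\infty$ boundary $\Gamma$, and let $0<T\le\infty$. We study the equations
\begin{equation}\tag{NS}\label{NS}
\pd_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\qquad \div u=0\qquad\text{in }\Omega\times(0,T),
\end{equation}
with no-slip boundary condition and initial condition
\begin{equation}\label{BC}
u|_\Gamma=0,\qquad u|_{t=0}=u_0 .
\end{equation}

We first recall what the local theory gives near a no-slip boundary. Kang \cite{Kang}, Seregin--\v Sver\'ak \cite{SS} and Chang--Kang \cite{CK} constructed bounded local solutions whose gradients are unbounded. If the pressure is assumed integrable, the Stokes equations have local second derivative estimates; see Seregin \cite{Ser} for a flat boundary, and Chen--Liang--Tsai \cite{CLT} for very weak solutions near a curved one. From these estimates \cite{CLT} obtains two derivatives for \eqref{NS} near a boundary regular point. It obtains a third derivative under the Navier condition, and states that a third is not expected under the no-slip condition. The obstruction is the relation $\Delta u=\nabla p$ on $\Gamma$. It makes the third normal derivative of $u$ behave like half a time derivative of the wall pressure gradient, and the local theory gives the pressure no regularity in time.

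For weak solutions of the global problem, take $d=3$ for the moment. The linear theory gives $\nabla^2u\in L^{5/4}$ up to the boundary \cite{SvW,GS}. Higher derivatives have bounds with time exponents less than one \cite{FGT,Duff}, such as $\nabla^3u\in L^{2/5}_tL^2_x$. A different line of work seeks bounds that scale like the dissipation $\iint|\nabla u|^2$. On the torus, Constantin \cite{Con} constructed weak solutions with vorticity $\omega\in L^\infty_tL^1_x$ and $\nabla^2u\in L^s$ for $s<\frac43$. Lions \cite{Lions} reached $L^{4/3,\infty}$, locally in space if there is a boundary. In the whole space, Vasseur \cite{Vas} and Choi--Vasseur \cite{CV} bounded the third derivatives of smooth solutions locally in $L^s$, $s<1$, and in $L^{1,\infty}$. Vasseur--Yang \cite{VY21} obtained $\nabla^2u\in L^{4/3,s}_{\rm loc}$, $s>\frac43$, for suitable weak solutions, and $\nabla^2\omega\in L^{1,s}_{\rm loc}$, $s>1$, for smooth ones. These third order bounds are not in Banach spaces, so they do not show that the distribution $\nabla^3u$ is a function. Yang \cite{Yang} treats bounded domains, with estimates that degenerate at the boundary. On the boundary itself, Vasseur--Yang \cite{VY23,VY24} bounded a local average of the vorticity in $L^{3/2,\infty}$.

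Throughout the paper we put
\begin{equation}\label{qM}
q=\frac{d+2}{d+1},\qquad M=\int_0^T\!\!\int_\Omega|\nabla u|^2\,dx\,dt+\|u_0\|_{W^{2,q}(\Omega)} .
\end{equation}

\begin{thm}[Third derivative estimate for no-slip BC]\label{thm1}
Let $u$ be a weak solution of \eqref{NS}--\eqref{BC} (see Definition \ref{def:ws}) with $u_0\in W^{2,q}(\Omega)\cap W^{1,q}_0(\Omega)$, and let $p$ be its pressure. Then the distributions $\nabla^3u$ and $\nabla^2p$ belong to $L^1(\Omega\times(0,T))$, and
\begin{equation}\label{main}
\|u\|_{L^1(0,T;W^{3,1}(\Omega))}+\|\nabla p\|_{L^1(0,T;W^{1,1}(\Omega))}\le CM,
\end{equation}
where $C$ depends only on $\Omega$.
\end{thm}

\emph{Comments on Theorem \ref{thm1}}:
\begin{enumerate}
\item We assume no smallness and no local or global energy inequality. For a Leray--Hopf solution, $M\le\frac12\|u_0\|_{L^2}^2+\|u_0\|_{W^{2,q}}$.
\item If $u_0$ is only in $L^2$, then $u(t_0)\in W^{2,q}\cap W_0^{1,q}$ for a.e.\ $t_0$. Hence $\nabla^3u,\nabla^2p\in L^1(\Omega\times(t_0,T))$ for every $t_0>0$.
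\item The integrals of $|\nabla^3u|$, $|\nabla^2p|$ and $|\nabla u|^2$ scale in the same way. Thus \eqref{main} lies at the level of the energy and does not exclude singularities.
\item Since $C$ is independent of $T$, rescaling time gives for viscosity $\nu>0$
\[
\nu^2\!\iint|\nabla^3u|+\nu\!\iint|\nabla^2p|\le C\mathcal E,\qquad \mathcal E=\nu\!\iint|\nabla u|^2+\nu\|u_0\|_{W^{2,q}},
\]
with $C$ independent of $\nu$.
\item The Navier boundary condition is not treated here.
\end{enumerate}

\begin{thm}[Applications]\label{thm2}
Under the assumptions of Theorem \ref{thm1}, with $C$ depending only on $\Omega$,
\begin{gather}
\operatorname*{ess\,sup}_{0<t<T}\int_\Omega|\nabla u(t)|\,dx+\int_0^T\!\!\int_\Omega\Big(\big|(\pd_t+u\cdot\nabla)\nabla u\big|+|\nabla^2u|^{4/3}\Big)dx\,dt\le CM,\label{app1}\\
\int_0^T\!\!\int_\Gamma\Big(|\nabla^2u|+|\nabla p|+|\nabla u|^{3/2}\Big)dS\,dt\le CM.\label{app2}
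\end{gather}
If $d=2$, then also
\begin{equation}\label{app3}
\int_0^T\|\nabla u(t)\|_{L^\infty(\Omega)}\,dt\le CM .
\end{equation}
\end{thm}

\emph{Comments on Theorem \ref{thm2}}:
\begin{enumerate}
\item The first term of \eqref{app1} extends Constantin's vorticity bound to no-slip walls and to the full gradient. By \eqref{app2}, the total flux $\int_0^T\!\int_\Gamma|\pd_n\omega|$ of vorticity through the wall is finite.
\item With viscosity $\nu$, \eqref{app2} gives $\int_0^T\!\int_\Gamma|\nu\nabla u|^{3/2}\le C\mathcal E$. Compared with \cite{VY23,VY24}, the wall stress is not averaged and the norm is strong. On the other hand, $\mathcal E$ contains the dissipation in all of $\Omega$, whereas \cite{VY24} uses only a boundary layer.
\item With viscosity $\nu$, the right side of \eqref{app3} becomes $C\nu^{-2}\mathcal E$, which is quadratic in the Reynolds number.
\end{enumerate}

The norm of the force that scales like \eqref{main} is $L^1$ in time. The next result shows that \eqref{main} cannot be deduced from a linear estimate in such a norm, in agreement with the expectation in \cite{CLT}.

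\begin{thm}[Failure for the Stokes equations]\label{thm3}
There are $g\in C_c^\infty(\Omega;\R^d)$ and $\theta_k\in C_c^\infty(0,1)$, with $\|\theta_k\|_{L^1}=1$, such that the solutions of
\[
\pd_tv_k-\Delta v_k+\nabla p_k=\theta_k(t)g(x),\qquad \div v_k=0,\qquad v_k|_\Gamma=0,\qquad v_k|_{t=0}=0
\]
satisfy $\|\nabla^3v_k\|_{L^1(\Omega\times(0,1))}\to\infty$.
\end{thm}

The proof of Theorem \ref{thm1} has three parts. Firstly, Hardy's inequality splits $u\cdot\nabla u$ into pieces on Whitney cubes whose sizes add up to the dissipation. We bound the Stokes pressure (in the terminology of \cite{LLP}) of each piece pointwise, by estimating tangential derivatives first, as in \cite{CLT}. The rest of the wall pressure is an average of $u\otimes u$. It is here that the linear theory fails, and we use the equation a second time to show that this average varies slowly in time. The price is a quadratic error, see Proposition \ref{prop:osc}.

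Secondly, we sum this error below the scale at which the local Reynolds number reaches one, and use the energy above that scale. This controls third derivatives at scales comparable to the distance to the wall. The choice of scale is in the spirit of \cite{VY23}, and the summation in Lemma \ref{lem:1d} is in the spirit of \cite{CDDD}.

Thirdly, at smaller scales we follow the trajectories of the mollified velocity, as in \cite{Vas,CV}. We test the equations with exact solutions of the adjoint problem linearized at an affine flow, which are superpositions of Kelvin waves \cite{CC}. The remaining error is quadratic in the deviation of $u$ from an affine field, and a case of Dorronsoro's inequality \cite{Dor} sums it over all scales.

Section \ref{sec2} fixes the notation and collects classical estimates. Sections \ref{sec3}, \ref{sec4} and \ref{sec5} carry out the three parts of the proof of Theorem \ref{thm1}. Section \ref{sec6} proves Theorems \ref{thm2} and \ref{thm3}. Section \ref{sec7} contains auxiliary lemmas.

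\section{Notations and preliminaries}\label{sec2}

\subsection{Notations}
We write $X\lec Y$ if $X\le CY$, where $C$ depends only on $\Omega$ and on the order of the derivatives involved, and $X\approx Y$ if $X\lec Y\lec X$. We write $\|\cdot\|_s$ for the norm of $L^s(\Omega)$, $n$ for the outward unit normal, and $\delta(x)=\operatorname{dist}(x,\Gamma)$. By scaling we may assume $\operatorname{diam}\Omega<1$. As no constant will depend on $T$, we may also assume $T<\infty$. Sums over $\ell$, $r$ or $R$ run over integer powers of $2$.

Put $a=\frac1{d+2}$ and $\sigma=1-\frac a2$. Then
\[
\frac dq=d-1+2a,\qquad \frac{d-1}q=d-2+3a,\qquad \sigma=\frac12+\frac1{2q}.
\]
Let $I_r(t)=(t-r^2,t)$. For $x\in\Gamma$ and a field $\varphi$ on $\Omega$, let
\[
\cM\varphi(x)=\sup_{r>0}r^{-d}\int_{\Omega\cap B(x,r)}|\varphi|,\qquad
\av{\varphi}_{x,r}=r^{-d}\int_\Omega e^{-|x-y|/r}|\varphi(y)|\,dy .
\]
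We have $\av\varphi_{x,r}\lec\cM\varphi(x)$, and $\av1_{x,r}\approx1$ for $r\le1$. For $x\in\Omega$ we define the seminorm
\[
W[w](x)=\delta(x)^{-3}\inf_{P}\fint_{B(x,\delta(x)/2)}|w-P|,
\]
where $P$ ranges over polynomial fields of degree at most $2$. It measures third derivatives at the scale $\delta(x)$. In particular $W[w](x)\lec\sup_{B(x,\delta(x)/2)}|\nabla^3w|$.

\subsection{Classical estimates}
Let $\PP$ be the Helmholtz projection, which is bounded on $L^q(\Omega)$. Let $A=-\PP\Delta$ be the Stokes operator, with $D(A)=W^{2,q}\cap W^{1,q}_0\cap L^q_\sigma$. For $w\in D(A)$, $\varpi\in W^{1,q}$ and $|\arg\lambda|\le\frac{3\pi}4$, the resolvent estimate \cite{Giga,FS} reads
\begin{equation}\label{res}
|\lambda|\|w\|_q+|\lambda|^{1/2}\|w\|_{W^{1,q}}+\|w\|_{W^{2,q}}+\|\nabla\varpi\|_q\lec\|\lambda w-\Delta w+\nabla\varpi\|_q .
\end{equation}
Such a pair $(w,\varpi)$ is smooth up to the boundary wherever $\lambda w-\Delta w+\nabla\varpi$ is smooth \cite[Chapter IV]{Gal}. By analyticity and elliptic regularity, for some $c>0$ and all $j,k\ge0$,
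\begin{equation}\label{semi}
\|\pd_t^ke^{-tA}\PP g\|_{W^{j,q}}\lec e^{-ct}\,t^{-k-j/2}\|g\|_q .
\end{equation}

Let $S(t)$ be the Dirichlet heat semigroup of $\Omega$. Its kernel satisfies \cite{EI}
\begin{equation}\label{heat}
|\nabla_x^jS(x,y,t)|\lec t^{-(d+j)/2}e^{-c|x-y|^2/t},\qquad j\le3,\quad t>0,\quad x,y\in\overline\Omega .
\end{equation}

Let $\cN$ be the symmetric Neumann function of $\Omega$, and $\cN_0$ the fundamental solution of $-\Delta$. For $j\ge0$,
\begin{equation}\label{neu}
|\nabla_x^j\nabla_y^2\cN|\lec|x-y|^{-d-j},\qquad
|\nabla_x^j\nabla_y^2(\cN-\cN_0)|\lec(|x-y|+\delta(y))^{-d-j}.
\end{equation}
The first bound is classical \cite{Kra}. It gives the second when $|x-y|\ge\delta(y)/2$, and the maximum principle in $x$ gives the remaining case.

\subsection{Weak solutions}
\begin{defn}\label{def:ws}
A \emph{weak solution} of \eqref{NS}--\eqref{BC} is a field $u\in L^\infty(0,T;L^2_\sigma)\cap L^2(0,T;H^1_0)$, weakly continuous in $L^2$ with $u(0)=u_0$, which satisfies \eqref{NS} against all divergence-free test fields in $C_c^\infty(\Omega\times(0,T))$.
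\end{defn}

For such a solution, $f=-u\cdot\nabla u$ belongs to $L^q(\Omega\times(0,T))$. Let $u_0\in D(A)$. By maximal regularity and uniqueness for the Stokes equations \cite{SvW,GS}, there is a pressure $p$ with $\pd_tu,\nabla^2u,\nabla p\in L^q(\Omega\times(0,T))$, and
\begin{equation}\label{duh}
u(t)=e^{-tA}u_0+\int_0^te^{-(t-s)A}\PP f(s)\,ds,\qquad \nabla p=(I-\PP)(f+\Delta u).
\end{equation}
For $u_0\in L^2_\sigma$ the same integrability holds away from $t=0$. We put $\Phi=f-\nabla p=\pd_tu-\Delta u$ for $0<t<T$. We extend $u$ and $\Phi$ by zero to $t<0$, and $u$ by zero outside $\Omega$.

\subsection{Whitney decomposition}
Fix a Whitney decomposition of $\Omega$ into cubes $Q$, with center $y_Q$ and side $h=h_Q$, such that $8Q\subset\Omega$, $\delta\approx h$ on $4Q$, and the cubes $4Q$ have bounded overlap. Let $\chi_Q\in C_c^\infty(2Q)$ be a partition of unity with $|\nabla\chi_Q|\lec h^{-1}$. Put
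\[
F_Q=\chi_Q\,u\otimes u,\qquad g_Q=-\div F_Q,\qquad D_Q(t)=\int_{4Q}\big(|\nabla u|^2+h^{-2}|u|^2\big)dx .
\]
Then $f=\sum_Qg_Q$. Hardy's inequality gives $\sum_QD_Q\lec\|\nabla u\|_2^2$. Sobolev's inequality gives $\|u\|_{L^{2(d+2)/d}(2Q)}\lec h^{2a}D_Q^{1/2}$, and therefore
\begin{equation}\label{atoms}
\|g_Q\|_q\lec h^{2a}D_Q,\qquad \|F_Q\|_1\lec h^2D_Q .
\end{equation}
Also $h^{-2a}\|\chi_Qu_0\|_q\lec|Q|^{1-1/q}\|u_0/\delta\|_{L^q(2Q)}$. By H\"older's and Hardy's inequalities,
\begin{equation}\label{mass}
\sum_Qh^{-2a}\Big(\|\chi_Qu_0\|_q+\int_0^T\|g_Q\|_q\,dt\Big)\lec M .
\end{equation}
Together with \eqref{semi} and \eqref{duh}, this implies
\begin{equation}\label{low}
\int_0^T\big(\|u\|_q+\|f\|_q\big)dt\lec M .
\end{equation}

\section{Estimates of the pressure}\label{sec3}

In this section we prove the pressure part of \eqref{main}, and estimate the space-time oscillation of $\Phi$ near $\Gamma$.

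\subsection{The Stokes pressure of a localized force}
For $w\in D(A)$, let $\pi[w]$ be the function with mean zero such that $\nabla\pi[w]=(I-\PP)\Delta w$. For smooth $\phi$ we have $\int\nabla w:\nabla^2\phi=-\int w\cdot\nabla\Delta\phi=0$. Hence
\[
\int_\Omega\nabla\pi[w]\cdot\nabla\phi=\int_\Omega\Delta w\cdot\nabla\phi=\int_\Gamma\pd_nw\cdot\nabla\phi\,dS .
\]
The field $\pd_nw$ is tangent to $\Gamma$. So $\pi[w]$ is harmonic, with Neumann data $-\div_\Gamma\pd_nw$. Let $q_1=\frac{dq}{d-1}$. Choose $\phi$ by solving the Neumann problem with right side in $L^{q_1'}$, and use the trace embedding $W^{1,q_1'}(\Omega)\to L^{q'}(\Gamma)$. Duality and the multiplicative trace inequality give
\begin{equation}\label{piL}
\|\pi[w]\|_{q_1}\lec\|\pd_nw\|_{L^q(\Gamma)}\lec\|w\|_{W^{1,q}}^{1-1/q}\|w\|_{W^{2,q}}^{1/q}.
\end{equation}
For $g\in L^q(\Omega)$, write $v_g(t)=e^{-tA}\PP g$ and $\pi_g(t)=\pi[v_g(t)]$.

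\begin{lem}\label{lem:atom}
Let $g\in L^q$ be supported in $2Q$. For $x\in\overline\Omega$ and $t>0$, put $\rho=|x-y_Q|+h+\sqrt t$. Then for $j\ge0$ and $k\in\{0,1\}$,
\begin{equation}\label{piatom}
|\pd_t^k\nabla^j\pi_g(x,t)|\lec t^{-\sigma-k}\rho^{-j-(d-1)/q}\|g\|_q .
\end{equation}
\end{lem}

\begin{proof}
Normalize $\|g\|_q=1$. For $t\ge1$ the claim follows from \eqref{semi}, so let $t<1$. Put $\tau=\pd_nv_g$ and $r=\kappa\rho$, where $\kappa=\kappa(\Omega)>0$ is small.

\smallskip\noindent\textbf{\textit{Step 1:}} For $x\in\Gamma$ we show
\begin{equation}\label{tau}
|\pd_t^k\nabla_\Gamma^j\tau(x,t)|\lec t^{-\sigma-k}\rho^{-j-(d-1)/q}.
\end{equation}
If $\sqrt t\ge r$, then $\rho\approx\sqrt t$. In this case \eqref{semi} and the Gagliardo--Nirenberg inequality give $\|\pd_t^kv_g\|_{C^{j+1}}\lec t^{-k-(j+1)/2-d/(2q)}$, which implies \eqref{tau}.

Let $\sqrt t<r$. For $\kappa$ small, $B(x,r)$ misses $2Q$ and lies in a chart in which $\Gamma$ is a graph $x_d=\gamma(x')$. The coordinates $z=(x',x_d-\gamma(x'))$ preserve volume. Take a cut-off function $\eta\in C_c^\infty(B(x,r))$ at scale $r$, equal to $1$ on $B(x,r/2)$, and set
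\[
X_i=r\big(\pd_{z_d}(z_d\eta)\,\pd_{z_i}-\pd_{z_i}(z_d\eta)\,\pd_{z_d}\big),\qquad 1\le i<d .
\]
These vector fields are divergence-free and tangent to $\Gamma$. They equal $r\pd_{z_i}$ on $B(x,r/2)$, and $|\nabla^jX_i|\lec r^{1-j}$. The Lie derivative $\cL_iw=X_i\cdot\nabla w-w\cdot\nabla X_i$ preserves the conditions $\div w=0$ and $w|_\Gamma=0$.

Let $|\lambda|\ge1/t$ and $|\arg\lambda|\le\frac{3\pi}4$. Let $w\in D(A)$ solve $\lambda w-\Delta w+\nabla\varpi=g$. The pair $(w,\varpi)$ is smooth in $\overline\Omega\cap B(x,r)$. For a word $\alpha$ in the indices $1,\dots,d-1$, put $w_\alpha=\cL^\alpha w\in D(A)$ and $\varpi_\alpha=X^\alpha\varpi$. Since $\cL_ig=0$, induction on $|\alpha|\ge1$ gives
\[
\lambda w_\alpha-\Delta w_\alpha+\nabla\varpi_\alpha=\sum_{|\beta|<|\alpha|}\Big(\sum_{j\le2}b_{\alpha\beta j}\nabla^jw_\beta+b_{\alpha\beta}\nabla\varpi_\beta\Big).
\]
The coefficients are supported in $\operatorname{supp}\eta$ and satisfy $|\nabla^ib_{\alpha\beta j}|\lec r^{j-2-i}$ and $|\nabla^ib_{\alpha\beta}|\lec r^{-i}$. We have $r^{-2}\le|\lambda|$. By a second induction, the left side of \eqref{res} for $(w_\alpha,\varpi_\alpha)$ is therefore $\lec1$. The trace inequality gives $\|\nabla w_\alpha\|_{L^q(\Gamma)}\lec|\lambda|^{\sigma-1}$.

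On $\Gamma$, where every $w_\beta$ vanishes, $X^\alpha\nabla w$ is a combination of the $\nabla w_\beta$, $|\beta|\le|\alpha|$, with bounded coefficients. Now write $\pd_t^kv_g(t)=\frac1{2\pi i}\int\lambda^ke^{\lambda t}w\,d\lambda$, over the boundary of $\{|\lambda|\ge1/t,\ |\arg\lambda|\le\frac{3\pi}4\}$. We obtain $\|X^\alpha\nabla\pd_t^kv_g(t)\|_{L^q(\Gamma)}\lec t^{-\sigma-k}$ for every $\alpha$. Sobolev's inequality on $\Gamma\cap B(x,r/2)$ gives \eqref{tau}.

\smallskip\noindent\textbf{\textit{Step 2:}} The pressure.
By \eqref{semi} and \eqref{piL}, $\|\pd_t^k\pi_g(t)\|_{q_1}\lec t^{-\sigma-k}$. Note that $d/q_1=(d-1)/q$. If $\delta(x)\ge r$, interior estimates for harmonic functions give \eqref{piatom}. Otherwise let $\bar x\in\Gamma$ be a nearest point to $x$. The local Schauder estimate for the Neumann problem in $\Omega\cap B(\bar x,2r)$ gives
\[
r^j|\pd_t^k\nabla^j\pi_g(x,t)|\lec r^{-d/q_1}\|\pd_t^k\pi_g\|_{q_1}+\sum_{i\le j+2}r^i\sup_{\Gamma\cap B(\bar x,2r)}|\pd_t^k\nabla^i_\Gamma\tau| .
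\]
The function $\rho$ is comparable to $\rho(x,t)$ on this ball, so \eqref{tau} gives \eqref{piatom}.
\end{proof}

With $\rho$ as in the lemma and $0\le b\le a/2$, we have
\begin{equation}\label{int}
\int_0^\infty\!\!\int_\Gamma t^{-\sigma}\rho^{1-d-3a}\Big(\frac\rho{\sqrt t}\Big)^bdS\,dt+\int_0^\infty\!\!\int_\Omega t^{-\sigma}\rho^{-d-3a}dx\,dt\lec h^{-2a}.
\end{equation}
Indeed, the first integral is $\lec\int_0^\infty t^{-1+(a-b)/2}(h+\sqrt t)^{b-3a}dt\approx h^{-2a}$, and the second is bounded by the same expression with $b=0$.

\subsection{Second derivatives of the pressure}
By \eqref{duh}, $p=p_1+p_2$, where $\nabla p_1=(I-\PP)f$ and $p_2=\pi[u]$. Moreover
\begin{equation}\label{dec}
\Phi=\sum_Q\PP g_Q-\nabla p_2,\qquad p_2(t)=\sum_Q\Big(\pi_{\chi_Qu_0}(t)+\int_0^t\pi_{g_Q(s)}(t-s)\,ds\Big).
\end{equation}
To justify the last formula, stop the integral in \eqref{duh} at $t-\ep$. The truncated integrals converge in $L^q(0,T;D(A))$ as $\ep\to0$, while by \eqref{semi} and \eqref{piL} the right side of the formula converges absolutely in $L^1(0,T;L^{q_1})$. We extend $\pi_g$ by zero to $t\le0$. In view of \eqref{mass}, if a seminorm is invariant under time translation and is $\lec h^{-2a}\|g\|_q$ on each $\pi_g$, then it is $\lec M$ on $p_2$.

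Outside $2Q$ we have $\PP g_Q=-\nabla_x\int\nabla_y^2\cN(x,y):F_Q(y)\,dy$. By \eqref{neu},
\begin{equation}\label{far}
|\nabla^j\PP g_Q(x)|\lec|x-y_Q|^{-d-1-j}\|F_Q\|_1\qquad(x\in\overline\Omega\setminus3Q).
\end{equation}
The same linear bound holds for differences of $F_Q$ at two times.

For $x\in\Gamma$, Lemma \ref{lem:prof} applies in the following three cases:
\begin{equation}\label{cases}
\begin{array}{llll}
\varphi=\chi_Qu_0:&\beta=d/q,&B\approx\|\chi_Qu_0\|_q,&\rho=|x-y_Q|;\\[2pt]
\varphi=\PP g_Q(t):&\beta=d/q,&B\approx h^{2a}D_Q(t),&\rho=|x-y_Q|;\\[2pt]
\varphi=\nabla\pi_g(t):&\beta=d-1+3a,&B\approx t^{-\sigma}\|g\|_q,&\rho=|x-y_Q|+\sqrt t.
\end{array}
\end{equation}
In the first two cases its hypotheses follow from H\"older's inequality, \eqref{atoms} and \eqref{far}. In the third they follow from Lemma \ref{lem:atom} and $\beta<d$. We also note that
\begin{equation}\label{int2}
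\int_\Gamma|x-y_Q|^{-d/q}\,dS\lec h^{-2a}.
\end{equation}

For $x\in\Gamma$, let $\mu_x$ be the measure on $\R$ which has density $\cM\Phi(x,t)$ on $(0,T)$ and an additional point mass $\cM u_0(x)$ at $t=0$.

\begin{lem}\label{lem:p}
We have $\int_\Gamma\mu_x(\R)\,dS\lec M$ and $\|\nabla p\|_{L^1(0,T;W^{1,1})}\lec M$.
\end{lem}

\begin{proof}
In each case of \eqref{cases}, $\cM\varphi(x)\lec B\rho^{-\beta}$. So the first bound follows from \eqref{dec}, \eqref{int}, \eqref{int2} and \eqref{mass}. Since $\|\Phi\|_1\le\cM\Phi(x)$ for every $x\in\Gamma$, it implies, together with \eqref{low}, that $\|\nabla p\|_{L^1(0,T;L^1)}\lec M$.

The bound for $\nabla^2p_2$ follows from Lemma \ref{lem:atom} and \eqref{int}. Up to a function of time,
\[
p_1=(-\Delta_{\R^d})^{-1}(\pd_iu_j\,\pd_ju_i)+\int_\Omega\nabla_y^2(\cN-\cN_0)(\cdot,y):(u\otimes u)(y)\,dy .
\]
By \cite{CLMS}, the norm of $\pd_iu_j\pd_ju_i$ in the Hardy space $\mathcal H^1(\R^d)$ is $\lec\|\nabla u\|_2^2$. Hence the Hessian of the first term has $L^1$ norm $\lec\|\nabla u\|_2^2$. By \eqref{neu}, the Hessian of the second has $L^1$ norm $\lec\|u/\delta\|_2^2\lec\|\nabla u\|_2^2$.
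\end{proof}

\subsection{Oscillation near the boundary}
For $x\in\Gamma$, $t>0$ and $r\le1$, define
\[
O_r[\varphi](x,t)=\inf_{c\in\R^d}\fint_{I_r(t)}\av{\varphi(s)-c}_{x,r}\,ds,\qquad
O_r=O_r[\Phi]+r^{-2}\one_{\{t<r^2\}}\av{u_0}_{x,r}.
\]
The expression $O_r[\varphi]$ is a seminorm in $\varphi$. The following estimate is the main point of the paper.

\begin{prop}\label{prop:osc}
There are functions $O_r'\ge0$ on $\Gamma\times(0,T)$ such that
\[
O_r(x,t)\lec O'_r(x,t)+r^{-1}\mu_x(I_r(t))^2,\qquad \sum_{r\le1}\int_0^T\!\!\int_\Gamma O_r'\,dS\,dt\lec M .
\]
\end{prop}

\begin{proof}
We treat the terms of \eqref{dec} separately. A family of terms is called \emph{summable} if it may be included in $O_r'$. We write $I=I_r(t)$, and use repeatedly that $\int_0^T\!\fint_{I_r(t)}\phi(s)\,ds\,dt\le\int_0^T\phi(s)\,ds$ for $\phi\ge0$ vanishing on $s<0$.

\smallskip\noindent\textbf{\textit{Step 1:}} The initial data and the Stokes pressure.
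By Lemma \ref{lem:prof}, $\sum_r\av{\chi_Qu_0}_{x,r}\lec|x-y_Q|^{-d/q}\|\chi_Qu_0\|_q$. So the term with $u_0$ is summable, by \eqref{int2} and \eqref{mass}.

Let $\varphi=\nabla\pi_g$, with $g$ supported in $2Q$ and $\|g\|_q=1$. Put $\beta=d-1+3a$ and $\rho(s)=|x-y_Q|+\sqrt s$. If $\rho(t)\le2r$, we take $c=0$ and use $\av{\varphi(s)}_{x,r}\lec s^{-\sigma}r^{-\beta}$. If $\rho(t)>2r$, then $r<\rho(s)\approx\rho(t)$ for positive $s\in I$, and we take $c=\fint_I\varphi(x,s)\,ds$. In this case Lemma \ref{lem:prof} bounds the spatial oscillation:
\[
\av{\varphi(s)-\varphi(x,s)}_{x,r}\lec s^{-\sigma}\rho(s)^{-\beta}\,r/\rho(s).
\]
For the temporal oscillation we use \eqref{piatom}, with $k=1$ if $t\ge2r^2$ and with $k=0$ otherwise:
\[
\fint_I|\varphi(x,s)-c|\,ds\lec\fint_I\one_{\{s>0\}}s^{-\sigma}\rho(s)^{-\beta}\min(1,r^2/s)\,ds .
\]
Since $\sqrt s\le\rho(s)$, in both cases
\[
O_r[\varphi](x,t)\lec\fint_I\one_{\{s>0\}}s^{-\sigma}\rho^{-\beta}\Big(\one_{\{\rho\le2r\}}\Big(\frac\rho r\Big)^\beta+\one_{\{\rho>r\}}\min\Big(1,\frac r{\sqrt s}\Big)\Big)ds,\qquad\rho=\rho(s).
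\]
The sum over $r$ of the last factor is $\lec1+\log(\rho/\sqrt s)\lec(\rho/\sqrt s)^{a/2}$. By \eqref{int}, $\sum_r\iint O_r[\varphi]\lec h^{-2a}$. Hence $O_r[\nabla p_2]$ is summable.

\smallskip\noindent\textbf{\textit{Step 2:}} The spatial oscillation of $\PP g_Q$.
From now on $\rho=|x-y_Q|>h$ and $\bar D_Q=\fint_ID_Q\,ds$. If $r>\rho$, we take $c=0$. If $r\le\rho$, we take $c=\fint_I\PP g_Q(x,s)\,ds$. By Lemma \ref{lem:prof} and \eqref{far},
\[
O_r[\PP g_Q]\lec h^{2a}\bar D_Q\,\rho^{-d/q}\min\Big(\frac r\rho,\Big(\frac\rho r\Big)^{d/q}\Big)+\one_{\{r\le\rho\}}Y_Q,
\]
where
\[
Y_Q=\rho^{-d-1}\fint_I\fint_I\|F_Q(s)-F_Q(s')\|_1\,ds\,ds'.
\]
The first term, summed over $Q$, is summable by \eqref{int2}.

\smallskip\noindent\textbf{\textit{Step 3:}} The temporal oscillation of $F_Q$.
Let $r\le\rho$ and $0<\ep\le1$, and let $u_\ep$ be a standard spatial mollification of $u$ at scale $\ep h$. Then
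\[
\|u\|_{L^2(2Q)}\lec hD_Q^{1/2},\qquad \|u-u_\ep\|_{L^2(2Q)}\lec\ep hD_Q^{1/2}.
\]
For $s'<s$ in $I$, the difference $u(s)-u(s')$ equals $\int_{s'}^s(\Delta u+\Phi)$, plus $u_0$ if $s'<0\le s$. Since $4Q\subset B(x,C\rho)$, the terms $\Phi$ and $u_0$ contribute at most $C\rho^d\mu_x(I)$ in $L^1(4Q)$. We mollify, and move one derivative of $\Delta u$ to the kernel. This gives
\[
\|u_\ep(s)-u_\ep(s')\|_{L^2(2Q)}\lec\ep^{-d-1}r^2h^{-1}\bar D_Q^{1/2}+\ep^{-d}h^{-d/2}\rho^d\mu_x(I).
\]
We also have
\[
\|F_Q(s)-F_Q(s')\|_1\lec\big(\|u(s)\|_{L^2(2Q)}+\|u(s')\|_{L^2(2Q)}\big)\|u(s)-u(s')\|_{L^2(2Q)} .
\]
The Cauchy--Schwarz and Young inequalities now yield
\begin{equation}\label{Y}
Y_Q\lec\rho^{-d-1}h^2\bar D_Q\Big(\ep+\ep^{-d-1}\frac{r^2}{h^2}\Big)+\ep^{-2d-1}h^{-d}\rho^{d-1}\mu_x(I)^2 .
\end{equation}

Choose $\ep=(r/\rho)^{1/(8d+2)}$. If $\ep\le h/\rho$, then $\ep^{-d-1}r^2/h^2\le\ep$, and \eqref{Y} becomes
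\begin{equation}\label{Y2}
Y_Q\lec\ep\rho^{-d-1}h^2\bar D_Q+\Big(\frac h\rho\Big)^d\Big(\frac r\rho\Big)^{1/2}r^{-1}\mu_x(I)^2 .
\end{equation}
If $\ep>h/\rho$, we simply use $Y_Q\lec\rho^{-d-1}h^2\bar D_Q$. For fixed $x$ and $Q$, this second case occurs for at most $C(1+\log(\rho/h))\lec\rho/h$ dyadic values $r\le\rho$. Also $\sum_{r\le\rho}\ep\lec1$. So the terms containing $\bar D_Q$, summed over $r$ and integrated, contribute
\[
\lec\sum_Q\int_0^TD_Q\,dt\int_\Gamma h\rho^{-d}\,dS\lec M .
\]
They are summable. Finally, $|y-x|\approx\rho$ for $y\in Q$, so
\[
\sum_{Q:\,\rho\ge r}\Big(\frac h\rho\Big)^d\Big(\frac r\rho\Big)^{1/2}\lec\int_{|y-x|\ge cr}\frac{r^{1/2}\,dy}{|y-x|^{d+1/2}}\lec1 .
\]
The last terms of \eqref{Y2} therefore add up to $\lec r^{-1}\mu_x(I)^2$.
\end{proof}

\section{Third derivatives at the scale of the distance to the boundary}\label{sec4}

Write $W(x,t)=W[u(t)](x)$. This section proves the following bound.

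\begin{prop}\label{prop:W}
We have $\int_0^T\!\int_\Omega W\,dx\,dt\lec M$.
\end{prop}

For $\bar x\in\Gamma$, let $\mathcal C(\bar x)=\{x\in\Omega:|x-\bar x|<2\delta(x)\}$. For $R\le1$, put
\[
U_R(\bar x,t)=R^{-1}\av{u(t-R^2)}_{\bar x,R}.
\]
Below, $U_R$ and $O_r$ are evaluated at $(\bar x,t)$, and $\mu(I_r)$ stands for $\mu_{\bar x}(I_r(t))$.

\subsection{A pointwise estimate}
\begin{lem}\label{lem:pt}
Let $R\le1$ be dyadic, $x\in\mathcal C(\bar x)$ and $\delta(x)\le R$. For a.e.\ $t$,
\[
W(x,t)\lec R^{-2}U_R+R^{-3}\mu(I_R)+\sum_{\delta(x)\le r\le R}r^{-1}O_r .
\]
\end{lem}

\begin{proof}
Let $r_0$ be the least dyadic number with $r_0\ge\delta(x)$. By \eqref{heat} with $j=3$,
\begin{equation}\label{WS}
W[S(\tau)\varphi](x)\lec r^{-3}\av\varphi_{\bar x,r}
\end{equation}
for $r_0\le r\le1$ and $r^2/4\le\tau\le r^2$. The same bound holds for $r=r_0$ and $0<\tau\le r_0^2$. To see this, take $P=0$ in the definition of $W$ and average \eqref{heat}, with $j=0$, over $B(x,\delta(x)/2)$.

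The field $u$ solves the Dirichlet problem for the heat equation with source $\Phi$. Hence
\[
u(t)=S(R^2)u(t-R^2)+\one_{\{t<R^2\}}S(t)u_0+\int_{I_R}S(t-s)\Phi(s)\,ds .
\]
By \eqref{WS}, the first two terms have the required bound. For the third, let $c_r$ attain the infimum in $O_r[\Phi]$. Then
\[
|c_r-c_{2r}|\lec O_r+O_{2r},\qquad |c_R|\lec O_R+R^{-2}\mu(I_R).
\]
Split $I_R$ into $J_{r_0}=I_{r_0}$ and $J_r=I_r\setminus I_{r/2}$, $r_0<r\le R$. Put $Z(\tau)=\int_0^\tau S(s)1\,ds$. Summation by parts shows that the third term equals
\[
\sum_{r_0\le r\le R}\int_{J_r}S(t-s)(\Phi(s)-c_r)\,ds+c_RZ(R^2)+\sum_{r_0\le r<R}(c_r-c_{2r})Z(r^2).
\]
By \eqref{WS}, the seminorm $W[\cdot](x)$ of the integral over $J_r$ is $\lec r^{-1}O_r$. Next, $Z(\infty)$ solves $-\Delta Z=1$ with zero boundary values, so it is smooth on $\overline\Omega$. Therefore \eqref{heat} gives
\[
|\nabla^3Z(r^2)|\lec1+\int_{r^2}^\infty s^{-3/2}ds\lec r^{-1}.
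\]
Adding these bounds proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:W}}
Call a dyadic number $R\le1$ \emph{good} at $(\bar x,t)$ if
\[
R^2U_R\le1\quad\text{and}\quad R\,\mu(I_R)\le1,
\]
and \emph{bad} otherwise. Define
\[
\mathcal B(\bar x,t)=\sum_{r\le1}\Big(rU_r^2+r^{-3}\min\big(1,r^2\mu(I_r)^2\big)\Big)+U_1+\mu(I_1).
\]
Then $r^{-3}\le\mathcal B$ for every bad $r$. We claim that
\begin{equation}\label{B}
\int_0^T\!\!\int_\Gamma\mathcal B\,dS\,dt\lec M .
\end{equation}
We have $U_r^2\lec r^{-2}\av{|u(t-r^2)|^2}_{\bar x,r}$ and $\int_\Gamma r^{-d}e^{-|\bar x-y|/r}dS\lec r^{-1}e^{-\delta(y)/(2r)}$. Hence
\[
\sum_r\int_0^T\!\!\int_\Gamma rU_r^2\lec\int_0^T\!\!\int_\Omega|u|^2\sum_rr^{-2}e^{-\delta/(2r)}\lec\int_0^T\!\!\int_\Omega\frac{|u|^2}{\delta^2}\lec M .
\]
The terms with $\mu$ are bounded by Lemmas \ref{lem:1d} and \ref{lem:p}, and the term $U_1$ by \eqref{low}. This proves \eqref{B}.

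Fix $(\bar x,t)$ with $\mathcal B<\infty$. All small $r$ are then good. Let $R$ be the largest good number. If $R<1$, then $2R$ is bad, so $R^{-3}\lec\mathcal B$. Whether $R<1$ or $R=1$, it follows that
\[
R^{-1}U_R+R^{-2}\mu(I_R)\lec\mathcal B .
\]
For $r\le R$ we have $r\mu(I_r)\le R\mu(I_R)\le1$. Proposition \ref{prop:osc} thus gives
\[
\sum_{r\le R}O_r\lec\sum_{r\le1}O'_r+\mathcal B .
\]
The integral of $\delta^{1-d}$ over $\mathcal C(\bar x)\cap\{\delta\le r\}$ is $\lec r$. So Lemma \ref{lem:pt} implies
\[
\int_{\mathcal C(\bar x)\cap\{\delta\le R\}}W\delta^{1-d}\,dx\lec\sum_{r\le1}O_r'+\mathcal B .
\]

Points with $\delta(x)>R$ exist only if $R<1$. At such points we use
\[
W\le\delta^{-3}\fint_{B(x,\delta/2)}|u|\le\delta^{-4}+G,\qquad G(x,t)=\delta^{-2}\fint_{B(x,\delta/2)}|u|^2 .
\]
The term $\delta^{-4}$ contributes $\lec R^{-3}\lec\mathcal B$. Altogether,
\[
\int_{\mathcal C(\bar x)}W\delta^{1-d}\,dx\lec\sum_{r\le1}O_r'+\mathcal B+\int_{\mathcal C(\bar x)}G\,\delta^{1-d}\,dx .
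\]
For each $x\in\Omega$, the set $\{\bar x\in\Gamma:x\in\mathcal C(\bar x)\}$ has area $\approx\delta(x)^{d-1}$. Moreover $\int_\Omega G\,dx\lec\|u/\delta\|_2^2$. We integrate over $\Gamma\times(0,T)$ and use \eqref{B} and Proposition \ref{prop:osc}. \qed

\section{Proof of Theorem \ref{thm1}}\label{sec5}

It remains to estimate $u$ at scales $\ell$ smaller than $\delta(x)$. Let $\cD=\Delta(\Delta-\nabla\div)$. If $\Theta$ has compact support, then $\cD\Theta$ is divergence-free and orthogonal to all polynomial fields of degree at most $3$. Let $\mathcal T$ be the set of $\Theta\in C_c^\infty(B_1;\R^d)$ with $\|\Theta\|_{C^{d+8}}\le1$. For $2\ell\le\delta(x)$, put
\[
V_\ell(x,t)=\sup_{\Theta\in\mathcal T}\Big|\int u(x+\ell y,t)\cdot\cD\Theta(y)\,dy\Big| .
\]

Fix a radial function $\phi\in C_c^\infty(B_{1/2})$ with $\int\phi=1$ and $\int|y|^2\phi=0$. Let $u^\ell=u*\ell^{-d}\phi(\cdot/\ell)$, a divergence-free field on $\R^d$. The deviation of $u$ from an affine field is measured by
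\[
e_\ell(x,y,t)=u(x+\ell y,t)-u^\ell(x,t)-\ell\,\nabla u^\ell(x,t)\,y,
\]
\[
E_\ell(x,t)=\int\frac{|e_\ell(x,y,t)|^2}{(1+|y|)^{d+5}}\,dy,\qquad E^0_\ell(x)=\int\frac{|e_\ell(x,y,0)|}{(1+|y|)^{d+4}}\,dy .
\]
Let $m(\cdot,t)$ be the Hardy--Littlewood maximal function on $\R^d$ of $|\nabla u|+|u|/\delta$. Then $\iint m^2\lec M$. The following bounds are immediate:
\begin{equation}\label{triv}
V_\ell^2\lec E_\ell,\qquad V_\ell\lec(\delta/\ell)^d\delta^3W,\qquad|\nabla u^\ell|\lec m,\qquad|u^\ell|\lec(\delta+\ell)\,m .
\end{equation}

\subsection{The adjoint problem for an affine flow}
\begin{lem}\label{lem:adj}
Let $\Lambda(s)$, $s_0<s<0$, be bounded measurable trace-free matrices with $\int_{s_0}^0|\Lambda|\,ds\le1$. Let $\Theta_0\in\mathcal T$. There is a divergence-free field $\Theta(y,s)$ on $\R^d\times[s_0,0]$, with $\cD\Theta(\cdot,0)=\cD\Theta_0$, such that
\begin{equation}\label{adj}
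(\pd_s+\Delta+\Lambda y\cdot\nabla-\Lambda^T)\cD\Theta+\nabla\Pi=0,\qquad\Pi=\Delta\div\big((\Lambda^T-\Lambda)\Theta\big).
\end{equation}
With constants independent of $s_0$, $\Lambda$ and $\Theta_0$, it satisfies
\begin{align}
|\nabla^j\Theta|&\lec(1+|y|)^{-d-j},&&j\le6,\label{T1}\\
|\nabla^j(\pd_s+\Delta)\Theta|&\lec|\Lambda(s)|(1+|y|)^{-d-j},&&j\le4,\label{T2}\\
|\nabla^j\Theta|&\lec(\sqrt{|s|}+|y|)^{-d-j},&&j\ge0,\ s\le-1.\label{T3}
\end{align}
\end{lem}

\begin{proof}
For divergence-free fields $\cD\Theta=\Delta^2\Theta$, and the Fourier transform of \eqref{adj} is
\begin{equation}\label{FT}
\big(\pd_s-|\xi|^2-(\Lambda^T\xi)\cdot\nabla_\xi\big)\hat\Theta=\Big(\Lambda^T-\frac{\xi\otimes\xi}{|\xi|^2}(\Lambda^T-\Lambda)+4\,\frac{\xi\cdot\Lambda\xi}{|\xi|^2}\Big)\hat\Theta .
\end{equation}
We solve \eqref{FT} backward along the characteristics $\dot\xi=-\Lambda^T\xi$, starting from $\hat\Theta(\xi,0)=(I-|\xi|^{-2}\xi\otimes\xi)\hat\Theta_0(\xi)$. Along them, $\xi\cdot\hat\Theta$ satisfies a homogeneous linear scalar equation, so it remains zero. The solution has the form
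\[
\hat\Theta(\xi,s)=e^{-\mathsf Q_s(\xi)}\,\mathsf U_s(\xi)\,\hat\Theta_0(\mathsf B_s\xi).
\]
Here $\mathsf B_s$ is a matrix with $|\mathsf B_s^{\pm1}|\lec1$, and $\mathsf Q_s$ is a quadratic form comparable to $|s||\xi|^2$. The matrix $\mathsf U_s$ is homogeneous of degree zero in $\xi$. Since $\int|\Lambda|\le1$, Gronwall's inequality bounds each of its derivatives on the unit sphere.

Each derivative of $\hat\Theta_0$ is $\lec(1+|\xi|)^{-d-8}$. Hence, for every multi-index $\alpha$,
\[
|\pd_\xi^\alpha\hat\Theta|\lec e^{-c|s||\xi|^2}\cdot\begin{cases}|\xi|^{-|\alpha|},&|\xi|\le1,\\ |\xi|^{-d-8},&|\xi|\ge1.\end{cases}
\]
A dyadic decomposition in $\xi$ and integration by parts give \eqref{T1} and \eqref{T3}. By \eqref{FT}, the transform of $(\pd_s+\Delta)\Theta$ obeys the same bounds multiplied by $|\Lambda(s)|(1+|\xi|)$. This gives \eqref{T2}.
\end{proof}

\subsection{A recursion between scales}
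Let $K\ge4$ be a power of $4$, to be chosen. Given $(x,t)$ and $\ell$, put $t_*=\max(0,t-K\ell^2)$, and let $X(s)$ solve
\[
\dot X(s)=u^\ell(X(s),s),\qquad X(t)=x .
\]
The field $u^\ell$ is bounded and Lipschitz in space, and its flow preserves Lebesgue measure.

\begin{lem}\label{lem:rec}
There is $\ep_0=\ep_0(\Omega)>0$ with the following property. Suppose that $\delta=\delta(x)\ge16\sqrt K\ell$ and
\begin{equation}\label{good}
\int_{t_*}^tm(X(s),s)\,ds\le\ep_0 .
\end{equation}
Then $|X(s)-x|\le\delta/8$ on $[t_*,t]$, and, with a constant independent of $K$,
\begin{multline}\label{rec}
V_\ell(x,t)\lec\one_{\{t>K\ell^2\}}\sum_{\sqrt K\le R\le\delta/(8\ell)}R^{-4}V_{R\ell}(X(t_*),t_*)+\one_{\{t\le K\ell^2\}}E^0_\ell(X(0))\\
+\frac{\ell^4}\delta W(x,t)+\int_{t_*}^t\Big(\frac{\ell^2}\delta(W+m^2)+\frac{E_\ell}\ell\Big)(X(s),s)\,ds .
\end{multline}
\end{lem}

\begin{proof}
The statement is invariant under the scaling of \eqref{NS}. We may take $\ell=1$ and shift time so that the interval is $[s_0,0]$, where $-K\le s_0<0$. Put $\Lambda(s)=\nabla u^1(X(s),s)$. By \eqref{triv} and Gronwall's inequality, a small $\ep_0$ ensures $\int|\Lambda|\le1$ and $|X(s)-x|\le\delta/8$.

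Let $H$ be the dyadic number with $\delta/16<H\le\delta/8$, so that $H\ge\sqrt K$. Fix $\chi_0\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and put $\chi(y)=\chi_0(y/H)$. Given $\Theta_0\in\mathcal T$, let $\Theta$ be the field of Lemma \ref{lem:adj}, and set
\[
\psi=\cD(\chi\Theta),\qquad\tilde u(y,s)=u(X(s)+y,s).
\]
We write $(\cdot,\cdot)$ for the $L^2$ product in $y$. Since $B(X(s),H)\subset B(X(s),\delta(X(s))/2)$, any field $\Xi$ supported in $B_H$ satisfies
\begin{equation}\label{useW}
|(\tilde u(s),\cD\Xi)|\lec H^d\|\cD\Xi\|_{L^\infty}\,\delta^3W(X(s),s).
\end{equation}

\smallskip\noindent\textbf{\textit{Step 1:}} The evolution of $(\tilde u,\psi)$.
Test \eqref{NS} with the divergence-free field $\psi(\cdot-X(s),s)$, which is supported in $\Omega$. We obtain
\[
\frac d{ds}(\tilde u,\psi)=\big(\tilde u,(\pd_s+\Delta-\dot X\cdot\nabla)\psi\big)+\int\tilde u\otimes\tilde u:\nabla\psi .
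\]
Write $\tilde u=L+e$, where $L=\dot X+\Lambda y$ and $e=e_1(X(s),y,s)$. Then
\[
\tilde u\otimes\tilde u=e\otimes e+\tilde u\otimes L+L\otimes\tilde u-L\otimes L .
\]
The last term contributes nothing, since $\psi$ is orthogonal to polynomials of degree at most $3$. The two middle terms contribute $(\tilde u,L\cdot\nabla\psi-\Lambda^T\psi)$. Using also $(\tilde u,\nabla(\chi\Pi))=0$, we get
\begin{equation}\label{evol}
\frac d{ds}(\tilde u,\psi)=\int e\otimes e:\nabla\psi+\big(\tilde u,\cD([\Delta,\chi]\Theta)\big)+(\tilde u,\mathcal R),
\end{equation}
where
\[
\mathcal R=\cD\big(\chi(\pd_s+\Delta)\Theta\big)+(\Lambda y\cdot\nabla-\Lambda^T)\psi+\nabla(\chi\Pi).
\]

By \eqref{T1}, $|\nabla\psi|\lec(1+|y|)^{-d-5}$. So the first term on the right of \eqref{evol} is $\lec E_1(X(s),s)$. By \eqref{T1} and \eqref{useW}, the second is $\lec\delta^{-3}W(X(s),s)$. By \eqref{adj}, $\mathcal R$ vanishes for $|y|<H/2$. By \eqref{T1} and \eqref{T2}, $|\mathcal R|\lec|\Lambda|H^{-d-4}$. Since $\fint_{B_H}|\tilde u|\lec\delta\,m(X(s),s)$, the third term is $\lec\delta^{-3}m(X(s),s)^2$. These bounds give the integral in \eqref{rec}.

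\smallskip\noindent\textbf{\textit{Step 2:}} The endpoints.
At $s=0$, the field $\psi-\cD\Theta_0=\cD(\chi\Theta-\Theta_0)$ vanishes for $|y|<H/2$. Elsewhere it is $\lec H^{-d-4}$. By \eqref{useW},
\[
|(\tilde u(0),\cD\Theta_0)|\le|(\tilde u(0),\psi(0))|+C\delta^{-1}W(x,0).
\]
If $s_0$ corresponds to the initial time, we subtract $L$ and use $|\psi|\lec(1+|y|)^{-d-4}$. This bounds $|(\tilde u(s_0),\psi(s_0))|$ by the term $E^0_\ell$ of \eqref{rec}. Otherwise $s_0=-K$, and we decompose
\[
\chi=\sum_{\sqrt K\le R\le H}\chi_R,\qquad\chi_{\sqrt K}=\chi_0(y/\sqrt K),\qquad\chi_R=\chi_0(y/R)-\chi_0(2y/R)\quad(R>\sqrt K).
\]
By \eqref{T3}, each field $y\mapsto R^d(\chi_R\Theta)(Ry,-K)$ belongs to $C\mathcal T$, with $C$ independent of $K$ and $R$. As $\cD$ has order four,
\[
|(\tilde u(-K),\psi(-K))|\lec\sum_{\sqrt K\le R\le H}R^{-4}V_R(X(-K),-K).
\]
We integrate \eqref{evol} and take the supremum over $\Theta_0\in\mathcal T$.
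\end{proof}

\subsection{Conclusion of the proof}
For dyadic $\ell$, put
\[
\mathsf a_\ell=\ell^{-3}\int_0^T\!\!\int_{\{x\in\Omega:\,\delta\ge2\ell\}}V_\ell\,dx\,dt .
\]
Each $\mathsf a_\ell$ is finite, and $\mathsf a_\ell=0$ for $\ell\ge1$. For $\ell<1$ we claim
\begin{equation}\label{arec}
\mathsf a_\ell\le C_0\sum_{R\ge\sqrt K}R^{-1}\mathsf a_{R\ell}+C_K\mathsf b_\ell,
\end{equation}
where $C_0$ is independent of $K$ and
\[
\mathsf b_\ell=\int_0^T\!\!\int_{\Omega\cap\{\delta\ge\ell\}}\frac\ell\delta(W+m^2)+\ell^{-2}\int_0^T\!\!\int_{\R^d}\Big(E_\ell+m\one_{\{2K\ell^2m>\ep_0\}}\Big)+\ell^{-1}\int_{\R^d}E_\ell^0 .
\]
We will use that, for each fixed $s$, the map $(x,t)\mapsto(X(t-s),t-s)$ preserves measure. There are three kinds of points.

Where $2\ell\le\delta<16\sqrt K\ell$, \eqref{triv} gives $\ell^{-3}V_\ell\le C_K(\ell/\delta)W$.

Where $\delta\ge16\sqrt K\ell$ and \eqref{good} holds, we multiply \eqref{rec} by $\ell^{-3}$ and integrate. Since $\delta(X(s))\approx\delta(x)$, this gives the right side of \eqref{arec}.

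Where \eqref{good} fails, we have $\int_{t_*}^t\big(m\one_{\{2K\ell^2m>\ep_0\}}\big)(X(s),s)\,ds>\ep_0/2$. By Chebyshev's inequality, the set of such points has measure
\[
\lec K\ell^2\iint m\one_{\{2K\ell^2m>\ep_0\}} .
\]
On this set we use $\ell^{-3}V_\ell\le\ell^{-4}+\ell^{-2}V_\ell^2\lec\ell^{-4}+\ell^{-2}E_\ell$. This proves \eqref{arec}.

Choose $K$ so large that $C_0\sum_{R\ge\sqrt K}R^{-1}\le\frac12$. We have $\sum_\ell\ell^{-2}\one_{\{2K\ell^2m>\ep_0\}}\lec Km$. Proposition \ref{prop:W} and Lemma \ref{lem:dor} then give $\sum_{\ell<1}\mathsf b_\ell\lec M$. We sum \eqref{arec} over $\ell\ge\ell_0$, absorb the first term, and let $\ell_0\to0$. The result is
\begin{equation}\label{asum}
\sum_\ell\mathsf a_\ell\lec M .
\end{equation}

The function $\phi-2^{-d}\phi(\cdot/2)$ is radial and supported in $B_1$. Its integral and its second moment vanish. Applying Newton's theorem twice, we can write it as $\Delta^2\zeta$ with $\zeta\in C_c^\infty(B_1)$. Since $\div u=0$, the operator $\Delta^2$ may be replaced by $\cD$ in any pairing with $u$. Therefore
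\[
|\nabla^3(u^\ell-u^{2\ell})|\lec\ell^{-3}V_\ell\qquad\text{where }\delta\ge2\ell .
\]
For each Whitney cube $Q$, choose a dyadic $\ell_Q\approx h$ with $4\ell_Q\le\delta$ on $Q$. Then $|\nabla^3u^{\ell_Q}|\lec W$ on $Q$, and
\[
u=u^{\ell_Q}+\sum_{\ell<\ell_Q}(u^\ell-u^{2\ell})\qquad\text{in }L^2 .
\]
By \eqref{asum}, the series of third derivatives converges absolutely in $L^1(Q\times(0,T))$. The same is true on a slightly larger open cube, so $\nabla^3u$ is a locally integrable function on $\Omega\times(0,T)$. Summing over $Q$ gives
\[
\int_0^T\!\!\int_\Omega|\nabla^3u|\lec\int_0^T\!\!\int_\Omega W+\sum_\ell\mathsf a_\ell\lec M .
\]
Since $\|u\|_{W^{3,1}}\lec\|\nabla^3u\|_1+\|u\|_1$, this estimate, \eqref{low} and Lemma \ref{lem:p} prove \eqref{main}. \qed

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm2}]
Differentiating \eqref{NS} shows that $U=\nabla u$ satisfies, in $\Omega\times(0,T)$,
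\begin{equation}\label{transport}
\pd_tU+\pd_j(u_jU)=\Delta U-\nabla^2p-U^2=:\mathcal F .
\end{equation}
By Theorem \ref{thm1}, $\|\mathcal F\|_{L^1}\lec M$. Extend $U$ and $\mathcal F$ by zero outside $\Omega$. Then \eqref{transport} holds in $\R^d\times(0,T)$. Indeed, cutting off a test function in the layer $\delta<\ep$ produces an error $\lec\|U\|_{L^2(\{\delta<\ep\})}\|u/\delta\|_{L^2}$, which tends to zero.

By the commutator lemma of DiPerna--Lions \cite[Lemma II.1]{DL}, the spatial mollifications $U_\ep$ satisfy $\pd_tU_\ep+u\cdot\nabla U_\ep=\mathcal F_\ep+o(1)$ in $L^1$. Multiply by $U_\ep/|U_\ep|$, integrate, and let $\ep\to0$. We get $\|U(t)\|_1\le\|\nabla u_0\|_1+\|\mathcal F\|_{L^1}$ for a.e.\ $t$. This bounds the first two terms of \eqref{app1}.

The Gagliardo--Nirenberg inequality \cite{Nir} gives $\|U\|_{W^{1,4/3}}\lec\|U\|_2^{1/2}\|U\|_{W^{2,1}}^{1/2}$. The trace inequality $\|w\|_{L^1(\Gamma)}\lec\|w\|_{W^{1,1}}$, applied to $w=|U|^{3/2}$, gives $\int_\Gamma|U|^{3/2}\lec\|U\|_2^{1/2}\|U\|_{W^{1,4/3}}$. By Young's inequality,
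\[
\|\nabla^2u\|_{4/3}^{4/3}+\int_\Gamma|\nabla u|^{3/2}\,dS\lec\|\nabla u\|_2^2+\|u\|_{W^{3,1}} .
\]
We integrate in time, and apply the same trace inequality to $\nabla^2u$ and $\nabla p$. This proves \eqref{app1} and \eqref{app2}. Finally, \eqref{app3} follows from the embedding $W^{2,1}(\Omega)\subset L^\infty(\Omega)$ for $d=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take $g\in C_c^\infty(2Q)$ with $\int g\ne0$, and let $\theta_k\ge0$ be supported in $(0,1/k)$. By \eqref{semi}, $v_k(t)\to v_g(t)$ in $W^{3,1}(\Omega)$ for each $t>0$. Suppose that $\|\nabla^3v_k\|_{L^1}$ is bounded along a subsequence. Then $v_g\in L^1(0,1;W^{3,1})$ by Fatou's lemma. By Lemma \ref{lem:atom} and \eqref{int}, $\nabla\pi_g\in L^1(0,1;W^{1,1})$. Hence $\pd_tv_g=\Delta v_g-\nabla\pi_g\in L^1(0,1;W^{1,1})$, and $v_g(t)\to\PP g$ in $W^{1,1}$ as $t\to0$. In particular $\PP g$ vanishes on $\Gamma$.

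Write $\PP g=g-\nabla\varpi$, with $\varpi$ smooth on $\overline\Omega$. Then $\nabla\varpi=0$ on $\Gamma$, so $\varpi$ is constant on each component of $\Gamma$. It follows that $\int_\Omega\nabla\varpi=\int_\Gamma\varpi n\,dS=0$. Since also $\int_\Omega\PP g=0$, we get $\int g=0$, a contradiction.
\end{proof}

\section{Auxiliary lemmas}\label{sec7}

\begin{lem}\label{lem:prof}
Let $x\in\Gamma$, $\rho,B>0$ and $0<\beta<d$, and let $\kappa=\kappa(\Omega)>0$ be fixed. Suppose that
\[
r^{-d}\int_{\Omega\cap B(x,r)}|\varphi|\le Br^{-\beta}\quad\text{for all }r>0,\qquad|\varphi|+\rho|\nabla\varphi|\le B\rho^{-\beta}\quad\text{in }\overline\Omega\cap B(x,\kappa\rho).
\]
Then $\cM\varphi(x)\lec B\rho^{-\beta}$, $\av\varphi_{x,r}\lec Br^{-\beta}$ for all $r>0$, and
\[
\av{\varphi-\varphi(x)}_{x,r}\lec Br\rho^{-\beta-1}\qquad\text{for }r\le\rho .
\]
\end{lem}

\begin{proof}
For the first bound, use the second hypothesis for radii below $\kappa\rho$, and the first for larger radii. The second bound follows from the first hypothesis by summing over the annuli $|y-x|\approx2^kr$.

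For the third, note that $x$ can be joined to $y\in\Omega$ by a path in $\overline\Omega$ of length $\lec|y-x|$. So there is $\kappa'>0$ such that $|\varphi(y)-\varphi(x)|\lec B\rho^{-\beta-1}|y-x|$ for $|y-x|\le\kappa'\rho$. On the annuli outside this ball, the average of $|\varphi-\varphi(x)|$ is $\lec B\rho^{-\beta}$, and the exponential weight has total mass $\lec r/\rho$.
\end{proof}

\begin{lem}\label{lem:1d}
Every finite nonnegative measure $\mu$ on $\R$ satisfies
\[
\sum_r\int_\R r^{-3}\min\big(1,r^2\mu(I_r(t))^2\big)\,dt\lec\mu(\R).
\]
\end{lem}

\begin{proof}
For dyadic $r$, consider the grid of intervals $J=[jr^2,(j+1)r^2)$, $j\in\mathbb Z$. These grids are nested. Each $I_r(t)$ meets at most two intervals $J$, and each $J$ is met for $t$ in a set of measure at most $2r^2$. So the left side is bounded by a constant times
\[
\sum_r\sum_Jr^{-1}\min\big(1,r^2\mu(J)^2\big)=\int_\R\sum_r\min\big(z_r(s),z_r(s)^{-1}\big)\,d\mu(s).
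\]
Here $z_r(s)=r\mu(J)$ for the interval $J$ of length $r^2$ containing $s$, which is positive for $\mu$-a.e.\ $s$. Since $z_{2r}\ge2z_r$, the inner sum is at most $4$.
\end{proof}

\begin{lem}\label{lem:dor}
With the notation of Section \ref{sec5},
\[
\sum_\ell\ell^{-2}\int_{\R^d}E_\ell(x,t)\,dx\lec\|\nabla u(t)\|_2^2,\qquad\sum_{\ell\le1}\ell^{-1}\int_{\R^d}E^0_\ell\,dx\lec\|u_0\|_{W^{2,1}(\Omega)} .
\]
\end{lem}

\begin{proof}
For fixed $y$, the map $u\mapsto e_\ell(\cdot,y)$ is a Fourier multiplier with symbol
\[
e^{i\ell\xi\cdot y}-\hat\phi(\ell\xi)(1+i\ell\xi\cdot y)=O\big((1+|y|)^2\min(1,\ell^2|\xi|^2)\big).
\]
The first bound follows from Plancherel's theorem and $\sum_\ell\ell^{-2}\min(1,\ell^4|\xi|^4)\lec|\xi|^2$.

Since $u_0$ vanishes on $\Gamma$, the Hessian of its zero extension is a measure. By the trace theorem, its total variation is $\lec\|u_0\|_{W^{2,1}(\Omega)}$. Taylor's formula and the evenness of $\phi$ then give
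\[
\int|e_\ell(x,y,0)|\,dx\lec\ell^2(1+|y|)^2\|u_0\|_{W^{2,1}(\Omega)} .
\]
The second bound follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CK} T.~Chang and K.~Kang, Local regularity near boundary for the Stokes and Navier--Stokes equations, \emph{SIAM J. Math. Anal.} 55 (2023); arXiv:2110.07162.
\bibitem{CLT} H.~Chen, S.~Liang and T.-P.~Tsai, The local regularity theory for the Stokes and Navier--Stokes equations near the curved boundary, arXiv:2510.13028.
\bibitem{CV} K.~Choi and A.~Vasseur, Estimates on fractional higher derivatives of weak solutions for the Navier--Stokes equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014).
\bibitem{CDDD} A.~Cohen, W.~Dahmen, I.~Daubechies and R.~DeVore, Harmonic analysis of the space BV, \emph{Rev. Mat. Iberoamericana} 19 (2003).
\bibitem{CLMS} R.~Coifman, P.-L.~Lions, Y.~Meyer and S.~Semmes, Compensated compactness and Hardy spaces, \emph{J. Math. Pures Appl.} 72 (1993).
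\bibitem{Con} P.~Constantin, Navier--Stokes equations and area of interfaces, \emph{Comm. Math. Phys.} 129 (1990).
\bibitem{CC} A.~D.~D.~Craik and W.~O.~Criminale, Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations, \emph{Proc. Roy. Soc. London A} 406 (1986).
\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).
\bibitem{Dor} J.~R.~Dorronsoro, A characterization of potential spaces, \emph{Proc. Amer. Math. Soc.} 95 (1985).
\bibitem{Duff} G.~F.~D.~Duff, Derivative estimates for the Navier--Stokes equations in a three-dimensional region, \emph{Acta Math.} 164 (1990).
\bibitem{EI} S.~D.~Eidelman and S.~D.~Ivasishen, Investigation of the Green matrix for a homogeneous parabolic boundary value problem, \emph{Trans. Moscow Math. Soc.} 23 (1970).
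\bibitem{FS} R.~Farwig and H.~Sohr, Generalized resolvent estimates for the Stokes system in bounded and unbounded domains, \emph{J. Math. Soc. Japan} 46 (1994).
\bibitem{FGT} C.~Foias, C.~Guillop\'e and R.~Temam, New a priori estimates for Navier--Stokes equations in dimension 3, \emph{Comm. Partial Differential Equations} 6 (1981).
\bibitem{Gal} G.~P.~Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems}, 2nd ed., Springer, 2011.
\bibitem{Giga} Y.~Giga, Analyticity of the semigroup generated by the Stokes operator in $L_r$ spaces, \emph{Math. Z.} 178 (1981).
\bibitem{GS} Y.~Giga and H.~Sohr, Abstract $L^p$ estimates for the Cauchy problem with applications to the Navier--Stokes equations in exterior domains, \emph{J. Funct. Anal.} 102 (1991).
\bibitem{Kang} K.~Kang, Unbounded normal derivative for the Stokes system near boundary, \emph{Math. Ann.} 331 (2005).
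\bibitem{Kra} Yu.~P.~Krasovskii, Isolation of singularities of the Green's function, \emph{Math. USSR-Izv.} 1 (1967).
\bibitem{Lions} P.-L.~Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol.~1}, Oxford University Press, 1996.
\bibitem{LLP} J.-G.~Liu, J.~Liu and R.~L.~Pego, Stability and convergence of efficient Navier--Stokes solvers via a commutator estimate, \emph{Comm. Pure Appl. Math.} 60 (2007).
\bibitem{Nir} L.~Nirenberg, On elliptic partial differential equations, \emph{Ann. Scuola Norm. Sup. Pisa} 13 (1959).
\bibitem{Ser} G.~Seregin, Some estimates near the boundary for solutions to the non-stationary linearized Navier--Stokes equations, \emph{Zap. Nauchn. Sem. POMI} 271 (2000).
\bibitem{SS} G.~Seregin and V.~\v Sver\'ak, On a bounded shear flow in half-space, \emph{Zap. Nauchn. Sem. POMI} 385 (2010).
\bibitem{SvW} H.~Sohr and W.~von Wahl, On the regularity of the pressure of weak solutions of Navier--Stokes equations, \emph{Arch. Math.} 46 (1986).
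\bibitem{Vas} A.~Vasseur, Higher derivatives estimate for the 3D Navier--Stokes equation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 27 (2010).
\bibitem{VY21} A.~Vasseur and J.~Yang, Second derivatives estimate of suitable solutions to the 3D Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 241 (2021).
\bibitem{VY23} A.~Vasseur and J.~Yang, Boundary vorticity estimates for Navier--Stokes and application to the inviscid limit, \emph{SIAM J. Math. Anal.} 55 (2023).
\bibitem{VY24} A.~Vasseur and J.~Yang, Layer separation of the 3D incompressible Navier--Stokes equation in a bounded domain, arXiv:2303.05236.
\bibitem{Yang} J.~Yang, Vorticity interior trace estimates and higher derivative estimates via blow-up method, arXiv:2308.09350.
\end{thebibliography}
\end{document}
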